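\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{cor}{Corollary}

\newcommand{\bd}{\partial}
\newcommand{\h}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mr}{\operatorname{mr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\CAT}{\operatorname{CAT}}

\title{Meridional rank and bridge number of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a hyperbolic knot whose group is generated by $m$ meridians has either bridge number at most $n(m)$ or an essential sphere meeting it in at most $2n(m)$ points, where $n(m)$ depends only on $m$. In particular, meridional rank bounds bridge number for hyperbolic knots of tunnel number one.
\end{abstract}

\maketitle

\section{Introduction}

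Let $K$ be a knot in $S^3$. The \emph{bridge number} $b(K)$ is the least $n$ for which some sphere cuts $(S^3,K)$ into two trivial tangles with $n$ arcs each. The \emph{meridional rank} $\mr(K)$ is the least number of meridians which generate $\pi_1(S^3\setminus K)$. A bridge sphere gives $\mr(K)\le b(K)$, and Cappell and Shaneson asked whether equality always holds \cite[Problem 1.11]{Kirby}. A weaker question is whether meridional rank gives any upper bound on bridge number. The answer is known in rank two.

\begin{thm}[Boileau--Zimmermann \cite{BZ}]
If $\mr(K)=2$, then $b(K)=2$.
\end{thm}

Equality has also been proved for many families, among them torus knots \cite{RZ}, generalized Montesinos knots \cite{LM}, knots with suitable Coxeter quotients \cite{BBK}, and certain iterated Whitehead doubles \cite{GGLW}. These proofs start from an explicit description of the knot. As far as we know, no bound has been available in meridional rank three, even for hyperbolic knots of tunnel number one.

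For closed manifolds the corresponding question compares rank with Heegaard genus.

\begin{thm}[Biringer--Souto \cite{BS}]
The Heegaard genus of a closed orientable hyperbolic 3-manifold is bounded in terms of the rank of its fundamental group and a lower bound for its injectivity radius.
\end{thm}

A bound on genus would not answer our question, since hyperbolic knots of tunnel number one can have arbitrarily large bridge number \cite{MMS}. We need surfaces of genus zero, and we must allow short geodesics. Our model for handling these is the following result.

\begin{thm}[Breslin \cite{Breslin}]\label{breslin}
In a hyperbolic 3-manifold, a simple geodesic which is short enough in terms of $g$ can be isotoped into any strongly irreducible Heegaard surface of genus $g$.
\end{thm}

We prove that meridional rank bounds the bridge number of a hyperbolic knot unless the knot has an essential tangle decomposition of bounded size.

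\begin{thm}\label{main}
For each $m$ there is a number $n=n(m)$ with the following property. If $K$ is a hyperbolic knot with $\mr(K)\le m$, then either $b(K)\le n$ or some essential sphere meets $K$ in at most $2n$ points.
\end{thm}

Knots of tunnel number one have no essential spheres \cite{GR}, so we obtain:

\begin{cor}
If a hyperbolic knot $K$ has no essential sphere, and in particular if it has tunnel number one, then $b(K)\le n(\mr(K))$. There are hyperbolic knots whose groups have two generators and whose meridional ranks are arbitrarily large.
\end{cor}

The proof passes through an analogue of Theorem \ref{breslin} with an algebraic hypothesis.

\begin{thm}\label{short}
For each $m$ there is $\epsilon(m)>0$ such that, if $K$ is a hyperbolic knot with $\mr(K)\le m$, then the primitive closed geodesics of length less than $\epsilon(m)$ in $S^3\setminus K$ form an unlink in $S^3$.
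\end{thm}

We do not compute $n(m)$, and we say nothing about equality. The weaker question remains open for satellite knots and for knots with essential spheres, although the remark at the end of the paper answers it for all hyperbolic knots of bounded volume.

The strategy is that of Theorem \ref{breslin}. One sweeps out the manifold by surfaces of bounded area, observes that such surfaces are too small to cut across a fat Margulis tube, and follows the sweepout until something changes sides. Here there is no Heegaard surface to start from, so the surfaces must be made from the generators. Section \ref{surface} does this. It straightens surfaces around geodesic obstacles, as in Soma's form \cite{Soma} of the shrinkwrapping of Calegari and Gabai \cite{CG}. Section \ref{unlink} proves Theorem \ref{short} by combining Breslin's projection argument with the Nielsen method of Kapovich and Weidmann \cite{KW}. Section \ref{sweepout} builds a sweepout by singular spheres. Section \ref{side} shows that, if Theorem \ref{main} fails, then every sphere with few punctures has a preferred side. This is the method of tangles of Robertson and Seymour \cite{RS}; compare its uses for knots in \cite{Pardon,BCTT,LdM}, and the alternative for tree-width in \cite{DPSS}, which has the same shape as Theorem \ref{main}. Section \ref{spheres} shows that the sweepout can never cross the preferred side, which is a contradiction.

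\medskip
\noindent\textit{Definitions.} Throughout, $K$ is a hyperbolic knot with $\mr(K)\le m$, the manifold $X=S^3\setminus K$ carries its complete hyperbolic metric, and $\Gamma=\pi_1X$ acts on $\h^3$. We put $A=30m$. A sphere transverse to $K$ is \emph{essential} if it meets $K$ in at least four points and is incompressible in the complement of $K$. If a 2-cycle $z$ bounds a singular 3-chain in an oriented 3-manifold, the local degree $u$ of the chain is called a \emph{degree function} of $z$. It is integer valued, locally constant off $z$, and compactly supported. We use the same letter for $z$ and its image.

\section{Finding a surface}\label{surface}

In this section we enclose a family of ideal triangles by singular spheres of area at most $A$, no matter how many triangles there are.

\medskip
\noindent\textit{Schedules.} Let $x_1,\dots,x_k\in\Gamma$ be meridians, where $k\le m$, and let $\xi_j\in\bd\h^3$ be the fixed point of $x_j$. Let $\tau$ be a tree with vertices $1,\dots,k$. It describes the free group $\mathbb F$ on the symbols $x_j$ as a free product of cyclic groups. Let $\T$ be the Bass--Serre tree of this splitting, and let $\phi$ be the equivariant map from its vertices to $\bd\h^3$ which sends the coset $\langle x_j\rangle$ to $\xi_j$. Write $[a,b]$ and $[a,b,c]$ for the geodesic and the ideal triangle spanned by the images of vertices $a,b,c$. They are taken to be empty if two of the images coincide.

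A \emph{schedule} is a finite sequence of triples $(a_i,b_i,c_i)$ such that each of $\{a_i,b_i\}$ and $\{b_i,c_i\}$ is an edge of $\T$ or an earlier pair $\{a_j,c_j\}$. For example, a path $v_0,\dots,v_r$ in $\T$ gives the \emph{fan} of triples $(v_0,v_j,v_{j+1})$. By concatenating fans, we can include any finite set of triples in a schedule.

Fix a schedule. Let $P\subset X$ be the union of the projections of its triangles, and let $E\subset X$ be the union of the projections of the geodesics $[a,b]$ for the edges of $\T$. Choose a closed horocusp $C\subset X$ which meets these finitely many triangles and geodesics only in their ends. We take it so small that its volume, the area of its boundary, and the length of a meridian on its boundary are at most $1$. Put $\bar C=C\cup K$.

\medskip
\noindent\textit{Admissible regions.} Let $\Omega$ be a connected 3-dimensional submanifold of $X$, with smooth boundary, which contains a neighborhood of $C\cup E\cup P$. Suppose that $\Omega$ has a complete Riemannian metric which is the given one on that neighborhood, and that $\Omega\setminus\operatorname{int}C$ is compact apart from finitely many hyperbolic cusps. We call $\Omega$ \emph{admissible} if its length metric is locally $\CAT(-3/4)$.

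Let $\hat\Omega$ be the universal cover of an admissible region. The components of the preimage of $C$ are horoballs. By lifting the geodesics given by the edges of $\tau$, we obtain horoballs $B_j\subset\hat\Omega$ corresponding to the points $\xi_j$, and meridians $\hat x_j\in\pi_1\Omega$ which preserve $B_j$ and map to $x_j$. Let $H$ be the group generated by the $\hat x_j$. There is an equivariant map $\psi$ from the vertices of $\T$ to the horoballs, sending $\langle x_j\rangle$ to $B_j$.

Say that a pair $\{a,b\}$ \emph{lifts} if $\psi(a)=\psi(b)$, or if $[a,b]$ lifts to a line from $\psi(a)$ to $\psi(b)$. Edges of $\T$ lift. Suppose that $(a,b,c)$ is in the schedule and that $\{a,b\}$ and $\{b,c\}$ lift. Lift the triangle $[a,b,c]$, starting from its end in $\psi(b)$. Two of its sides are the given lines, so $\{a,c\}$ lifts. This conclusion is immediate if the triangle is empty. By induction, each triangle of the schedule has a lift with ends in $\psi(a),\psi(b),\psi(c)$.

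Put $\tilde\Omega=\hat\Omega/H$, and let $\tilde P$ be the image in $\tilde\Omega$ of these lifts. The images of the $B_j$ are the \emph{special cusps}. There are at most $m$ of them, and they contain the ends of $\tilde P$. The meridian lifts to a closed loop in each special cusp, so the cusp extends to a covering space of $\bar C$. Making these extensions gives a 3-manifold $W\supset\tilde\Omega$ and an immersion $\pi:W\to S^3$.

\begin{lemma}\label{enclose}
There is a Lipschitz map $z$ from a finite union of 2-spheres to $W$, with a degree function $u$, such that:
\begin{enumerate}
\item the part of $z$ outside $\pi^{-1}(\bar C)$ has area at most $A$;
\item every point of $\tilde P\setminus\pi^{-1}(\bar C)$ lies on $z$ or in the closure of $\{u\ne0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega$ is negatively curved, it is aspherical and every subgroup $\mathbb Z^2$ of $\pi_1\Omega$ is peripheral. By Thurston's hyperbolization theorem, its interior is homeomorphic to a complete hyperbolic manifold in which $C$ is a cusp. Remove the interiors of the special cusps from the interior of $\tilde\Omega$. By the Tameness Theorem \cite{Agol,CG}, what remains is exhausted by compact cores, each meeting the boundary of each special cusp in a meridional annulus or a torus. Choose such a core $M$ so large that it contains $\tilde P\setminus\pi^{-1}(\bar C)$ and its frontier $\Sigma$ misses $\tilde P$. We may assume that $\bd\Sigma$ consists of Euclidean meridians. There are at most $2m$ of them.

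Inside $W$, attach a 2-handle to $M$ along each annulus and a solid torus along each torus. This kills the generators of $H=\pi_1M$. The resulting manifold $M^+$ is simply connected, so its boundary consists of spheres and $\Sigma$ is planar. No component of $\Sigma$ is a sphere or a disk, because $M$ is aspherical and meridians are nontrivial.

Let $Y$ be the completion of $\tilde\Omega\setminus\tilde P$ in its length metric.

\begin{claim}
The space $Y$ is locally $\CAT(-3/4)$.
\end{claim}

\noindent\textit{Proof.} Only points over $\tilde P$ need to be checked. Near such a point $\tilde P$ is the cone over a graph $\Theta\subset S^2$ which is a finite union of closed half great circles, since the triangles have no finite vertices. Locally $Y$ is the hyperbolic cone over the completion $\bar D$ of a component of $S^2\setminus\Theta$. The spherical surface $\bar D$ is locally $\CAT(1)$. By \cite[II.3.14, II.4.16]{BH}, it suffices to show that $\bar D$ has no closed geodesic shorter than $2\pi$.

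Such a geodesic would lie over an open hemisphere. No half great circle is contained in the hemisphere, so the components of the complement of $\Theta$ in the hemisphere are simply connected. Central projection takes them to simply connected polygonal domains in the plane, and it preserves local geodesics. The completions of these domains are $\CAT(0)$, so they have no closed geodesics. \hfill$\Box$

\medskip
Triangulate $\Sigma$ with one vertex on each boundary circle and no other vertices. There are at most $6m$ triangles. Homotope each interior edge to a geodesic in $Y$, keeping its endpoints fixed. The boundary of each triangle lifts to a closed curve in a $\CAT(-3/4)$ space. By Reshetnyak's theorem \cite{Resh}, this curve bounds a 1-Lipschitz image of a convex region in the plane of curvature $-3/4$. The boundary of the region is mapped by arc length, and geodesic sides correspond to geodesic sides. The region has area at most $4\pi/3$, or at most $4\pi/3+1$ if one side is a boundary circle of $\Sigma$. We obtain a map $\Sigma\to Y$ of area at most $8\pi m+2m\le A$. Since $Y$ is aspherical, this map is homotopic in $Y$ to the inclusion, relative to $\bd\Sigma$.

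Project to $\tilde\Omega$ and add the disks of $\bd M^+\setminus\Sigma$. This defines $z$, and (1) holds. Let $u$ be the local degree of the sum of $M^+$ and the track of the homotopy. Suppose that $x\in\tilde P\setminus\pi^{-1}(\bar C)$ is not on $z$ and that $\tilde P$ is a smooth surface without boundary near $x$. The two points of $Y$ over $x$ are boundary points of half-balls, so the homotopy can be pushed off them. Hence $u(x)=1$. Such points are dense in the part of $\tilde P$ outside $z\cup\pi^{-1}(\bar C)$, which proves (2).
\end{proof}

\section{Finding an unlink}\label{unlink}

Short geodesics have disjoint tubes whose radii tend to infinity as their lengths tend to zero \cite{Meyerhoff}. Thus Theorem \ref{short} is a consequence of the next lemma.

\begin{lemma}\label{tubes}
There is $R=R(m)$ such that, if the components of a geodesic link $G\subset X$ have disjoint embedded tubes of radius $R$, then $G$ is an unlink in $S^3$.
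\end{lemma}

\noindent\textit{The Nielsen method.} We use the following case of \cite[Theorem 2.4]{KW}. There are constants $\delta$ and $\kappa=\kappa(m)$ with this property. For a nontrivial subgroup $J<\Gamma$, let $\Lambda(J)$ be its limit set, and let $Z(J)$ be the set of points of $\h^3$ moved at most $\delta$ by some nontrivial element of $J$. Let $\mathcal X(J)$ be the union of the geodesics with both endpoints in $Z(J)\cup\Lambda(J)$. Suppose that $\Gamma$ is generated by at most $m$ nontrivial subgroups and is not their free product. Then they have conjugates which still generate $\Gamma$, and for two of these conjugates the sets $\mathcal X$ are within distance $\kappa$.

\begin{proof}[Proof of Lemma \ref{tubes}]
If a boundary torus of the exterior of $G$ in $S^3$ is compressible, then that component of $G$ bounds a disk missing the others. By induction on the number of components, it is enough to derive a contradiction when $G$ is nonempty and all these tori are incompressible.

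The \emph{depth} of a point of $X$ is its distance from the complement of the tubes. The depth of a subset of $X$ or $\h^3$ is the supremum of the depths of its points. A set of meridians has \emph{depth at most $d$} if the tree $\tau$ can be chosen so that $[a,b]$ has depth at most $d$ for every edge $\{a,b\}$ of $\T$.

\begin{claim}\label{depth}
There is a universal constant $r_0$ such that, if a set of at most $m$ meridians has depth at most $d$ and $d+A+r_0\le R$, then $[a,b]$ has depth at most $d'=d+A+2$ for all vertices $a,b$ of $\T$.
\end{claim}

\noindent\textit{Proof.} Suppose not. Choose a path $v_0,\dots,v_r$ in $\T$, with $r$ least, for which $[v_0,v_r]$ has depth greater than $d'$. Use its fan as the schedule. An ideal triangle lies within distance $1$ of the union of any two of its sides, so $P$ has depth at most $d'+1$.

The metric in a tube is $d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,dl^2$. Between depths $d'+2$ and $d'+3$, interpolate from $\sinh\rho$ and $\cosh\rho$ to $e^\rho/2$, and then continue as a cusp. If $r_0$ is large, this gives a complete metric on $\Omega=X\setminus G$ with curvature at most $-3/4$. So $\Omega$ is admissible. Let $z$ and $u$ be given by Lemma \ref{enclose}.

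The group $H$ is generated by meridians of $K$, so it maps trivially to $\pi_1(S^3\setminus G)$. The peripheral subgroups of $G$ inject into this group. Therefore $H$ meets all their conjugates trivially.

Let $e\subset\hat\Omega$ be the lift of $[v_0,v_r]$. Consider a component of the preimage of the tubes in which $e$ has depth greater than $d'$. This component embeds in $\tilde\Omega$. Its points of depth $s$ form a flat plane $\Pi_s$, properly embedded in both $\hat\Omega$ and $\tilde\Omega$. By the coarea inequality there is a generic $s\in[d+1,d'-1]$ for which $z\cap\Pi_s$ has length less than $2$. The line $e$ crosses $\Pi_s$ in exactly two points $q,q'$, and their distance is at least $2$.

Project $z\cap\Pi_s$ orthogonally to the line through $q$ and $q'$ in $\Pi_s$. The projection misses a point between them. So there is a straight line $\ell\subset\Pi_s$ which separates $q$ from $q'$ and misses $z$. Since $u$ has compact support, it vanishes near $\ell$. Hence $\ell$ misses $\tilde P$.

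Let $D\subset\hat\Omega$ be a half-plane of $\Pi_s$ bounded by $\ell$. The lifted triangles of the fan miss $\bd D$, so the intersection numbers of the three sides of each triangle with $D$ add up to zero. The lifts of the geodesics $[v_j,v_{j+1}]$ have depth at most $d$ and miss $D$. It follows that $e$ has intersection number zero with $D$. But $e$ crosses $D$ exactly once. \hfill$\Box$(Claim \ref{depth})

\begin{claim}\label{merge}
There is $c=c(m)\ge A+r_0$ with the following property. Suppose that $\Gamma$ is generated by $j\ge2$ sets of meridians, at most $m$ meridians in all, that each set has depth at most $d$, and that $d+c<R$. Then $\Gamma$ is generated by $j-1$ sets, with the same total number of meridians, each of depth at most $d+c$.
\end{claim}

\noindent\textit{Proof.} Let $J$ be the group generated by one of the sets, and let $\xi$ be the fixed point of one of its meridians. The orbit $J\xi$ is dense in $\Lambda(J)$. By Claim \ref{depth}, geodesics with endpoints in $\Lambda(J)$ have depth at most $d'$. In particular no nontrivial element of $J$ preserves a lift of a tube, so $Z(J)$ has depth at most $\delta$.

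If $g\in J$ moves a point at most $\delta$, then by convexity it moves every point of the ray from there to a fixed point of $g$ at most $\delta$. This ray lies in $Z(J)$ and ends in $\Lambda(J)$. Since triangles are thin, every ray from a point of $\mathcal X(J)$ to $\xi$ therefore has depth at most $d'+\delta+5$.

A knot group is not a nontrivial free product. After conjugating the sets, which does not change their depths, two of them generate groups $J_1,J_2$ with $\mathcal X(J_1)$ and $\mathcal X(J_2)$ within distance $\kappa$. The geodesic joining fixed points of meridians in these two sets then has depth at most $d'+\delta+\kappa+10$. Join the two trees by this edge. \hfill$\Box$(Claim \ref{merge})

\medskip
Put $R=(m+2)c$. Start with a generating set of at most $m$ meridians, regarded as sets with one element and depth $0$. By Claim \ref{merge}, $\Gamma$ is generated by a single set of depth at most $mc$. For this set the image of $\phi$ consists of all parabolic fixed points of $\Gamma$, and these are dense in $\bd\h^3$. By Claim \ref{depth}, every geodesic in $\h^3$ has depth less than $R$. This is false for the lifts of $G$.
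\end{proof}

\section{Finding a sweepout}\label{sweepout}

Call an open set $S\subset S^3$ \emph{spherical} if it has the form $\pi(\{u\ne0\})$, where $\pi:W\to S^3$ is a local diffeomorphism, $u$ is a degree function of a Lipschitz map $z$ from a finite union of 2-spheres to $W$, and the part of $z$ outside $\pi^{-1}(\bar C)$ has area at most $A$. The frontier of $S$ is then contained in $\pi(z)$. Volumes are measured in $X$.

\begin{lemma}\label{sweep}
For every sufficiently small horocusp $C$ there are spherical sets $S_0=\emptyset,S_1,\dots,S_r=S^3$ with $\vol(S_i\setminus S_{i-1})\le3A$ for all $i$.
\end{lemma}

We will pass from one set to the next through an admissible region. These regions are $\mu$-bubbles in the sense of Gromov \cite{Gromov}.

\begin{lemma}\label{barrier}
Let $X_0\subset X$ be a closed domain which contains $C$ and has smooth compact boundary. There is a domain $\Omega\supset X_0$ with smooth compact boundary such that $\vol(\Omega\setminus X_0)\le\area(\bd X_0)+1$ and the length metric of $\Omega$ is locally $\CAT(-3/4)$.
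\end{lemma}

\begin{proof}
By mean curvature we mean the sum of the principal curvatures, with the sign for which it is positive on the boundary of a ball. Choose a smooth function $h\ge-1$ on the compact set $\overline{X\setminus X_0}$ which exceeds the mean curvature along $\bd X_0$ and satisfies $\int(h+1)\le1$. Among sets $\Omega\supset X_0$ of finite perimeter, minimize
\[
\area(\bd\Omega)-\int_{\Omega\setminus X_0}h .
\]
The surface $\bd X_0$ is a strict barrier. So a minimizer exists, and its boundary is a smooth surface disjoint from $X_0$, with mean curvature $h$ (see \cite[Section 5]{Gromov}). Comparison with $X_0$ gives the bound on volume.

Alexander, Berg and Bishop \cite{ABB} proved that a Riemannian 3-manifold with boundary is locally $\CAT(k)$ if its sectional curvatures are at most $k$ and its boundary has Gaussian curvature at most $k$ wherever both principal curvatures are negative. At such a point of $\bd\Omega$ the principal curvatures have sum at least $-1$, hence product at most $1/4$. The Gaussian curvature there is at most $-3/4$.
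\end{proof}

\begin{proof}[Proof of Lemma \ref{sweep}]
Take at most $m$ meridians which generate $\Gamma$, and any tree $\tau$. Then $\phi$ maps onto the set of parabolic fixed points. The manifold $X$ is a finite union of convex ideal polyhedra \cite{EP}. Divide their faces into ideal triangles, and choose a schedule which includes all of these. Let $\Delta_1,\dots,\Delta_r\subset X$ be the triangles of the schedule, in order.

We construct $S_i$ together with a cycle $z_i\subset S^3$ as in the definition of a spherical set, so that
\[
\Delta_1\cup\dots\cup\Delta_i\subset\bar S_i\cup z_i\cup\bar C .
\]
Begin with $S_0$ and $z_0$ empty. Given $S_{i-1}$, consider the closed set
\[
(\bar S_{i-1}\cup z_{i-1}\cup\Delta_i\cup E\cup C)\cap X .
\]
Its frontier lies in a compact Lipschitz surface of area at most $A+\pi+1$. For such a surface Minkowski content equals area \cite[3.2.39]{Federer}. So the set has a smooth closed neighborhood $X_0$ with $\area(\bd X_0)\le2A+10$ and $\vol(X_0\setminus S_{i-1})\le2$. Apply Lemma \ref{barrier}, and let $\Omega_i$ be the component of the result which contains $C$. Then
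\[
\vol(\Omega_i\setminus S_{i-1})\le2A+13\le3A .
\]
The region $\Omega_i$ is admissible for the first $i$ terms of the schedule. Apply Lemma \ref{enclose}, and add an open collar to $W$ if it has boundary. The spherical set $S_i=\pi(\{u\ne0\})$ lies in $\Omega_i\cup K$, and it has the required property with $z_i=\pi(z)$.

Finally, $\Omega_r$ contains $C$ and all faces of the polyhedra, so it contains the boundary sphere of each truncated polyhedron. This sphere is null-homotopic in the aspherical space $\Omega_r$. Lifting to $\h^3$ shows that the null-homotopy covers the truncated polyhedron. Hence $\Omega_r=X$, and we may take $S_r=S^3$, with $W=S^3$, $z$ empty and $u=1$.
\end{proof}

\section{Finding a big side}\label{side}

In this section all spheres are transverse to $K$ and meet it in at most $2n$ points, and all balls are bounded by such spheres. We write $B^c$ for the ball complementary to $B$. A family of disjoint spheres cuts $S^3$ into \emph{pieces}, each of which is the complement of finitely many balls.

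\begin{lemma}\label{big}
Suppose that $b(K)>n$ and that no essential sphere meets $K$ in at most $2n$ points. Then one can assign $U(B)\in\{0,1\}$ to every ball so that:
\begin{enumerate}
\item $U(B)+U(B^c)=1$, and $U(B)=0$ if $B\cap K$ is empty or a trivial tangle.
\item $U(B)$ is unchanged by a generic isotopy of $B$ in $S^3$ during which $\bd B$ meets $K$ in at most $2n$ points.
\item If a properly embedded disk in $B\setminus K$ cuts $B$ into $B_1$ and $B_2$, then $U(B)=U(B_1)+U(B_2)$.
\item For a piece $M$ with complementary balls $B_j$, put $U(M)=1-\sum U(B_j)$. In any finite family of disjoint spheres, one piece has $U=1$ and the others have $U=0$.
\end{enumerate}
\end{lemma}

The side of a sphere with $U=1$ is its \emph{big side}. The value of $U$ on a ball bounded by a sphere of the family is the sum of its values on the pieces in that ball. So the distinguished piece in (4) lies on the big side of every sphere of the family.

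\begin{proof}
We first define integers $U(B)$, invariant under isotopies of $(S^3,K)$, which satisfy (3) and $U(B)+U(B^c)=1$. We use induction on $p=|\bd B\cap K|$. If $p\le2$, then exactly one side meets $K$ in the empty set or an unknotted arc, because $K$ is prime and nontrivial. Give that side the value $0$. Property (3) is automatic for a disk whose boundary is inessential in $\bd B\setminus K$.

Let $p\ge4$. The sphere $\bd B$ has a compressing disk $D$ in the complement of $K$. Surgery along $D$ gives two spheres with fewer punctures. Applying formula (3) to the side containing $D$ determines a number $U_D(B)$. We must show that it does not depend on $D$.

If $D$ and $D'$ are disjoint, then each disk survives surgery along the other. By induction, $U_D(B)$ and $U_{D'}(B)$ are given by the same formula in terms of the three spheres obtained by surgery along both. Any two compressing disks on the same side are joined by a sequence in which consecutive disks are disjoint, by the usual outermost arc argument. So we are done unless there are disks on both sides and every disk on one side meets every disk on the other.

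In that case compress $\bd B$ as far as possible into $B$, obtaining balls $B_j\subset B$, and as far as possible into $B^c$, obtaining balls $B'_l\subset B^c$. The boundaries of all these balls are incompressible in the complement of $K$ \cite{CaG}, \cite[Section 5]{Scharlemann}. Hence each has two punctures. If all the balls contained unknotted arcs, then $\bd B$ would be a bridge sphere and $b(K)\le n$. Since $K$ is prime, at most one contains a knotted arc. Therefore $\sum U(B_j)+\sum U(B'_l)=1$. This says that disks on the two sides give the same value.

Next we prove (4), by induction on the sum of $\max(p-2,0)$ over the family. If some sphere has $p\ge4$, then an innermost disk argument gives a compressing disk for one of the spheres whose interior misses the family. Surgery along it cuts one piece into two. By (3), their values add up to the value of that piece, and the other pieces keep their values. So the induction applies. If every sphere has $p\le2$, then no two of the sides with value $1$ are disjoint. Hence one piece lies in all these sides. It has value $1$, and the other pieces have value $0$.

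Applied to one sphere, (4) gives $U(B)\in\{0,1\}$. A trivial tangle is cut by disks into unknotted arcs, which gives (1). When a sphere passes through a tangency with $K$, the sphere with more punctures has a compressing disk which cuts off an unknotted arc and leaves the sphere with fewer punctures. This gives (2).
\end{proof}

Surgery along a disk which meets $K$ can be performed as an isotopy, shrinking the disk until it misses $K$, followed by a surgery as in (3). So (3) holds for such disks too, provided that the spheres in the isotopy have at most $2n$ punctures.

\section{Finding embedded spheres}\label{spheres}

In this section \emph{bounded} means bounded in terms of $m$. We compare the sets of Lemma \ref{sweep} with the big sides of Lemma \ref{big}.

\medskip
\noindent\textit{The thick part.} Fix a small Margulis constant. Remove from $X$ the cusp of the thin part and the Margulis tubes of radius at least $1$. The remaining compact manifold $N$ has bounded geometry, so it has a triangulation whose tetrahedra are bilipschitz to a regular one, with a universal constant \cite{BreslinThick,Bowditch}. The closure of $S^3\setminus N$ consists of the tubes and a solid torus $V$ with core $K$. The \emph{weight} of a curve in $\bd N$, or of a surface, is the number of its intersections with the 1-skeleton $N^{(1)}$. We always take $C$ at distance at least $1$ from $N$.

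Center a ball of small universal radius at each vertex $v$ of $N$. For a spherical set $S$, let $a_v$ be the proportion of that ball which lies in $S$. Say that $S$ \emph{covers} $v$ if $a_v>1/2$. By the relative isoperimetric inequality,
\begin{equation}\label{iso}
\sum_v\min(a_v,1-a_v)\ \text{ is bounded.}
\end{equation}
Now move the triangulation by a small random homeomorphism, as in the deformation theorem of Federer and Fleming \cite[4.2]{Federer}. The expected number of intersections of $\pi\circ z$ with the 1-skeleton is at most a constant times $A$. By \eqref{iso}, the expected number of vertices which land in the minority part of their balls is bounded. So there is $w=w(m)$ such that, for every spherical set, some homeomorphism $f$ of $S^3$ has these properties:
\begin{itemize}
\item $\pi\circ z$ meets $f(N^{(1)})$ transversally, at most $w$ times, and misses the vertices;
\item apart from at most $w$ \emph{exceptional} vertices, $f(v)\in S$ if and only if $S$ covers $v$.
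\end{itemize}

\medskip
\noindent\textit{Deep tubes and small spheres.} The meridian of $V$ has length at most $6$ \cite{AgolSix,Lackenby}. Choose $L=L(m)\ge w$ so large that $V$ has a meridian of weight at most $L$, and every tube without such a meridian has radius at least $R(m)$. Call the tubes without such a meridian \emph{deep}. By Lemma \ref{tubes}, their cores form an unlink.

An embedded sphere is \emph{small} if it has weight at most $w$, meets each face of $N$ in arcs joining distinct edges, meets each tetrahedron in disks, and meets $V$ and the tubes in standard pieces. A standard piece is a meridian disk crossing the core once, or a disk or annulus pushed from the boundary torus into a thin collar. A small sphere meets $K$ at most $w$ times. Since $L\ge w$, it contains no meridian disk of a deep tube.

We need the following form of the sphere theorem.

\begin{lemma}\label{MY}
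Let $\Lambda$ be a properly embedded 1-manifold in an orientable 3-manifold. Let $z$ be a map from finitely many spheres which meets $\Lambda$ transversally in at most $w$ points. Then $z$ is homologous to an integer combination of disjoint embedded spheres, each isotopic to a sphere meeting $\Lambda$ in at most $w$ points.
\end{lemma}

\begin{proof}
Pass to a compact neighborhood $M$ of $z$. After a small homotopy, $z$ is smooth and crosses a product neighborhood $\Lambda\times D^2$ in at most $w$ fiber disks. Choose a metric on $M$ with convex boundary which is a product on $\Lambda\times D^2$, with $\area(D^2)=1$, and which is so small elsewhere that $\area(z)<w+1$.

Meeks and Yau \cite[Theorem 7]{MY} proved that the $\pi_1$-module $\pi_2M$ has a finite sequence of generators, each of least area among spheres outside the submodule generated by its predecessors. These generators have disjoint or equal images, and each is an embedding or a double cover of a projective plane. Each component of $z$ lies in the submodule spanned by the generators of area less than $w+1$. The double covers are null-homologous. An embedded sphere of area less than $w+1$ meets some parallel copy $\Lambda\times\{y\}$ in at most $w$ points.
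\end{proof}

\begin{lemma}\label{separate}
For every spherical set $S$ there is a collection of at most $(w+1)^2$ small spheres such that any two non-exceptional vertices, one covered and one not, are separated by a sphere of the collection.
\end{lemma}

\begin{proof}
After composing $\pi$ with $f^{-1}$, we may assume that $f$ is the identity; areas play no further role. Let $\Lambda$ be the union of the open edges met by $\pi\circ z$, and put $\Theta=N^{(1)}\setminus\Lambda$. The graph $\Theta$ has at most $w+1$ components. Each lies in $S$ or misses $S$. Let $x\in S$ and $y\notin S$ be vertices. It suffices to find a small sphere which misses $\Theta$ and separates $x$ from $y$.

Apply Lemma \ref{MY} to $z$ in $W\setminus\pi^{-1}(\Theta)$, using the 1-manifold $\pi^{-1}(\Lambda)$. We get a homologous combination of disjoint embedded spheres $\Sigma_j$. It has a degree function $u'$ which agrees with $u$ on $\pi^{-1}(\Theta)$. The relatively compact region $\{u'\ne0\}$ is bounded by some of the $\Sigma_j$. It contains a preimage of $x$ and no preimage of $y$. Since $\pi$ is a local diffeomorphism, the projection of its boundary has nonzero intersection number with a path from $x$ to $y$. So the same is true of some $\pi(\Sigma_j)$.

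This singular sphere is homotopic in $S^3\setminus\Theta$ to one meeting $\Lambda$ at most $w$ times. Apply Lemma \ref{MY} again, in $S^3\setminus\Theta$. One of the resulting embedded spheres separates $x$ from $y$ and can be given weight at most $w$.

Among embedded spheres which miss $\Theta$ and separate $x$ from $y$, choose one of least weight, and then with the fewest components of intersection with faces. After a surgery along a disk missing $N^{(1)}$, one of the two new spheres still separates $x$ from $y$. So the usual normalization arguments show that our sphere meets faces in arcs joining distinct edges, meets tetrahedra in disks, and meets $V$ and the tubes in incompressible surfaces. An incompressible planar surface in a solid torus is a meridian disk or a boundary parallel disk or annulus. An isotopy inside the solid tori now makes the sphere small.
\end{proof}

\begin{lemma}\label{common}
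For each $q$ there is $n=n(m,q)\ge w$ with the following property. Suppose that $K$ and $n$ satisfy the hypotheses of Lemma \ref{big}. Given at most $q$ small spheres and at most $q$ vertices, some other vertex lies on the big side of all the spheres.
\end{lemma}

\begin{proof}
Let $F$ be the union of the closed tetrahedra which meet one of the spheres or contain one of the given vertices. Their number is bounded in terms of $m$ and $q$. Let $Q$ be the union of $F$, the solid torus $V$, the tubes which meet $F$ and are not deep, and a collar of the boundary in each deep tube which meets $F$. The spheres lie in the interior of $Q$.

Up to homeomorphism, a torus contains only finitely many graphs with a given number of edges. Apply this to the 1-skeleton of $F$ in each component of $\bd N$ which meets $F$. For $V$ and for the tubes which are not deep, first add a meridian of weight at most $L$ to the graph, so that the homeomorphisms extend over the solid torus and preserve its core. It follows that the pair $(Q,K)$, together with the triangulation of $F$, is homeomorphic to one of finitely many \emph{models}. The list of models depends only on $m$ and $q$. Each model contains finitely many small spheres up to isotopy preserving $K$. We replace our spheres by fixed, mutually transverse representatives.

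Every construction below is made once and for all in each model. We choose $n$ so that every sphere which occurs in these finitely many constructions, including those which occur during isotopies, has at most $2n$ punctures.

Taking the spheres in turn, surger each along innermost disks of the spheres already obtained. This produces a disjoint family in $Q$. Let $M$ be its piece with $U(M)=1$.

\begin{claim}\label{tet}
The piece $M$ contains the interior of a tetrahedron which is not in $F$.
\end{claim}

\noindent\textit{Proof.} If not, then $M$ is the union of $M_1=M\cap Q$ and the inner parts $T_1,\dots,T_j$ of some deep tubes. The pair $(M_1,K\cap M_1)$ belongs to a finite list. The cores of the $T_i$ form an unlink in $S^3$, and the complement of $M$ consists of balls. Hence $M_1$ contains disjoint compressing disks $D_1,\dots,D_j$ for the tori $\bd T_i$. Choose such disks once and for all in the model.

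The curve $\bd D_i$ bounds a disk in the exterior of $T_i$ in $S^3$, so it is a longitude of $T_i$. Thus the union of $T_i$ with a neighborhood of $D_i$ is a ball $B_i$. As a pair with $K$, it is homeomorphic to the neighborhood of $D_i$. So $B_i\cap K$ is a trivial tangle and $U(B_i)=0$.

Removing these balls from $M$ leaves a punctured 3-sphere $M_2$ which lies in the model. Tube its boundary spheres together along arcs missing $K$, and then shrink the resulting sphere, inside $M_2$, to a tiny sphere missing $K$. By (1), (2) and (3) of Lemma \ref{big}, the values of the balls complementary to $M_2$ add up to $1$. So $U(M_2)=0$. Then $U(M)=U(M_2)+\sum U(B_i)=0$, a contradiction. \hfill$\Box$(Claim \ref{tet})

\medskip
Let $x$ be the center of the tetrahedron given by Claim \ref{tet}. For each ball $B$ bounded by a sphere of the disjoint family, $U(B)=1$ if and only if $x\in B$. All the surgeries take place in $Q$, away from $x$. Both $U$ and the indicator of containing $x$ are additive under these surgeries, and both add up to $1$ on complementary balls. Hence they also agree for the original spheres. The tetrahedron misses the original spheres and contains none of the given vertices, so any of its vertices will do.
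\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S_0,\dots,S_r$ be given by Lemma \ref{sweep}. By \eqref{iso} and the bound on $\vol(S_i\setminus S_{i-1})$, the number of vertices covered by $S_i$ but not by $S_{i-1}$ is at most some $q_0=q_0(m)$. Put $q=q_0+2(w+1)^2$ and $n=n(m,q)$. Suppose that $b(K)>n$ and that no essential sphere meets $K$ in at most $2n$ points.

Apply Lemma \ref{separate} to each $S_i$. Let $\mathcal V_i$ be the set of vertices which are not exceptional for $S_i$ and lie on the big side of every sphere in the resulting collection. None of these spheres separates two vertices of $\mathcal V_i$. Hence $S_i$ covers either all of $\mathcal V_i$ or none of it.

Apply Lemma \ref{common} to the collections for $S_{i-1}$ and $S_i$ together. As the given vertices, take those which are exceptional for either set and those which are covered by $S_i$ but not by $S_{i-1}$. We obtain a vertex in $\mathcal V_{i-1}\cap\mathcal V_i$ which is covered by $S_{i-1}$ if it is covered by $S_i$. So every $\mathcal V_i$ is nonempty, and if $S_i$ covers $\mathcal V_i$, then $S_{i-1}$ covers $\mathcal V_{i-1}$. But $S_r=S^3$ covers every vertex and $S_0=\emptyset$ covers none. This contradiction proves the theorem.
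\end{proof}

\noindent\textbf{Remark.} The proof of Claim \ref{tet} also bounds $b(K)$ in terms of $\mr(K)$ and $\vol(X)$ for every hyperbolic knot, whether or not it has essential spheres. If the volume is bounded, then $N$ has boundedly many tetrahedra, and we may take $F=N$ and $M=S^3$. The knot is then obtained from one of finitely many tangles in a punctured 3-sphere by gluing in trivial tangles. The gluing maps are realized by braids, which add no maxima.

\end{document}
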